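\documentclass[a4paper,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{ssect}[subsection]{}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{remk}[subsection]{Remark}
\theoremstyle{plain}
\newtheorem{lemm}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{theo}[subsection]{Theorem}
\newtheorem{coro}[subsection]{Corollary}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\bD}{\mathbb D}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\fo}{\mathfrak o}
\newcommand{\Qlb}{\overline{\Q}_\ell}
\newcommand{\RHom}{R\mathcal H\mathit{om}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}
\title{Independence of $\ell$ on quasi-excellent schemes}
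\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By theorems of Gabber and Zheng, the six operations preserve compatible systems of $\ell$-adic complexes over a finite field and over the ring of integers of a local field. We prove the same over an excellent henselian local ring of any dimension with finite residue field. This follows from a stability theorem on all noetherian quasi-excellent schemes, where compatibility is tested on valued fields. Over a local field, or any nontrivially valued henselian field with finite residue field, we show that stability holds for each Weil element of nonzero degree separately.
\end{abstract}

\section*{Introduction}

A family of $\ell$-adic complexes on a variety over a finite field is called $E$-compatible if its local Frobenius traces lie in a field $E$ and do not depend on $\ell$. Gabber showed that the six operations preserve this property \cite[Th.~2]{Fuj}. Zheng proved the analogue over a local field and over its ring of integers \cite[1.16, 4.15]{Zhe}, extending results of Ochiai \cite{Och} and Vidal \cite{Vid} on constant coefficients. In these theorems the base is an excellent henselian local ring with finite residue field, of dimension at most one.

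We remove the restriction on the dimension (\ref{th.main}). The base may thus be $\Z_p[[t_1,\dots,t_n]]$, or any quotient of it. More generally, we define compatibility on an arbitrary scheme by testing it on valued fields with finite residue field, and we prove its stability on all noetherian quasi-excellent schemes (\ref{th.qe}). The proof also sharpens Zheng's theorem over a local field $K$. Given one Weil element $\sigma$ of nonzero degree, it suffices to assume compatibility for $\sigma$ at the points fixed by $\sigma$ (\ref{th.sigma}). This refinement is false over finite fields.

Testing compatibility on valuations is an idea of Lu and Zheng, who showed that it gives the usual notion over the ring of integers of a local field \cite[Cor.~1.3]{LZ}. They deduced independence of $\ell$ for constant coefficients over henselian valued fields \cite[Appendix]{Kat}. For families of geometric origin there are further results, by Guignard \cite{Gui} and, through motives, by Cisinski and D\'eglise \cite{CD,Cis}. Our systems need not come from geometry, nor from a scheme of finite type over $\Z$.

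Zheng's proof uses regular Galois alterations. De Jong's theorem \cite{dJ97} does not supply them over a base of large dimension, and Gabber's local uniformizations \cite{ILO} are neither proper nor Galois. We use instead finite families of alterations with rational weights, such that the weighted number of Frobenius-fixed preimages of a general fixed point is one. Examples come from the twisting device of Deligne and Lusztig \cite{DL}, which Zheng also uses.

The results are stated in \S\ref{s1}, with examples showing their limits. Weighted alterations are introduced in \S\ref{s2}. In \S\ref{s3} we construct regular ones over complete local rings, by combining de Jong's theorem with Gabber's method of partial algebraization \cite[IV, V]{ILO}. In \S\ref{s4} we deduce that each local trace of $Rf_*L$ is a rational linear combination of local traces of $L$, with coefficients independent of $\ell$. The proofs are completed in \S\ref{s5}. Finite group actions are treated in \S\ref{s6}.

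\section{Compatible systems and the six operations}\label{s1}

\begin{ssect}\label{ss.sys}
Fix a field $E$ of characteristic $0$, a set $I$, and for each $\lambda\in I$ a prime $\ell_\lambda$ and an embedding $E\to\overline{\Q}_{\ell_\lambda}$. We view $E$ as a subring of $\prod_\lambda\overline{\Q}_{\ell_\lambda}$. Let $X$ be a scheme on which the $\ell_\lambda$ are invertible. A \emph{system} on $X$ is a family $L=(L_\lambda)\in\prod_\lambda D^b_c(X,\overline{\Q}_{\ell_\lambda})$. Functors and alternating traces are taken componentwise. Membership in $E$ can be checked on pairs of indices, so \emph{in all proofs we assume that $I$ is finite}.

The \emph{six operations} are $\otimes$, $\RHom$, $f^*$, the functor $Rf_*$ for $f$ of finite type, and $Rf_!$, $Rf^!$ for $f$ separated of finite type. On noetherian quasi-excellent schemes they preserve $D^b_c$, by Gabber's finiteness theorem (\cite[XIII]{ILO}, \cite[\S6.7]{BS}).

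For a henselian valued field $K$ with finite residue field, $\overline K$ denotes an algebraic closure and $W_K\subset\operatorname{Aut}(\overline K/K)$ the Weil group. Lifts of the geometric Frobenius have degree $1$. Valuations may have any rank, and may be trivial.
\end{ssect}

Let $A$ be an excellent henselian local ring with finite residue field, in which the $\ell_\lambda$ are invertible, and let $X$ be of finite type over $A$. A point $x\in X$ is locally closed if and only if $\kappa(x)$ is finite over $\Frac(A/\mathfrak p)$ for a prime $\mathfrak p$ with $\dim A/\mathfrak p\le1$. Then $\kappa(x)$ is finite, or is the fraction field of an excellent henselian discrete valuation ring with finite residue field.

\begin{defn}\label{def.pt}
A system $L$ on $X$ is \emph{$E$-compatible} if $\Tr(\sigma,L_{\bar x})\in E$ for every locally closed point $x$ and every $\sigma\in W_{\kappa(x)}$.
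\end{defn}

This is Gabber's definition when $A$ is a field, and Zheng's \cite[1.14, 4.13]{Zhe} when $A$ is a discrete valuation ring. By \cite[1.15]{Zhe}, it suffices to consider $\sigma$ of positive degree.

\begin{theo}\label{th.main}
Let $A$ be an excellent henselian local ring with finite residue field, of any dimension. On schemes of finite type over $A$, the six operations preserve $E$-compatibility.
\end{theo}

\subsection{Frobenius fields}\label{ss.frob}
A \emph{Frobenius field} is a perfect field $M$ with a henselian valuation ring $\cO_M$, of finite residue field $\F_q$, such that $\Gal(\overline M/M)\to\Gal(\overline\F_q/\F_q)$ is bijective. We write $q=q(M)$, and $F\in\Gal(\overline M/M)$ for the geometric Frobenius. The strict henselization of $\cO_M$ has fraction field $\overline M$. In particular, the value group is divisible.

(a) If $\sigma\in W_K$ has positive degree, the closed subgroup that it generates injects into the Galois group of the residue field. So $\overline K{}^\sigma$ is a Frobenius field, with $F=\sigma$. For instance, the extension of degree $n$ of a Frobenius field is one, with Frobenius $F^n$.

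(b) A subfield of $M$ that is algebraically closed in $M$ is a Frobenius field with the same $q$. Indeed, it is perfect and henselian, it contains $\mu_{q-1}$, and its Galois group is a quotient of that of $M$. An ultrapower of $M$ is also a Frobenius field with the same $q$, since it has exactly one extension of each degree.

(c) Let $M_0$ be a Frobenius field and $y\colon\Spec M_0\to Y$ a morphism. Suppose given a Frobenius field $M$, a ring $\cO_M\subset V\subset M$, an isomorphism of valued fields between the residue field of $V$ and $M_0$, and an extension of $y$ to $\Spec V$. We call the resulting point $\Spec M\to Y$ a \emph{generization} of $y$. Note that $V$ is henselian and $q(M)=q(M_0)$.

Suppose that $Y$ is the spectrum of a discrete valuation ring $R$, that $y$ lies over the closed point, and that $M_0$ is algebraic over the residue field. Then $y$ has a generization with $M$ algebraic over $\Frac R$. To see this, extend the valuation to an algebraic closure of $\Frac R$, lift $F$ to the decomposition group, and let $M$ be the fixed field of the lift. It is perfect and henselian, with trivial inertia group and residue field $M_0$. Now compose its valuation with that of $M_0$.

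\begin{defn}\label{def.val}
Let $S$ be a scheme on which the $\ell_\lambda$ are invertible, and $X$ an $S$-scheme. A \emph{Frobenius point} of $X$ over $S$ is a morphism $x\colon\Spec M\to X$, with $M$ a Frobenius field, such that $\Spec M\to S$ extends to $\Spec\cO_M$. For a system $L$ on $X$, put
\[t_L(x)=\Tr(F,L_{\bar x}).\]
We call $L$ \emph{$(E,q)$-compatible} over $S$ if $t_L(x)\in E$ for all such $x$ with $q(M)=q$. We call it \emph{valuatively $E$-compatible} if this holds for all $q$.
\end{defn}

Theorem \ref{th.main} follows at once from the next two theorems.

\begin{theo}\label{th.qe}
On noetherian quasi-excellent $S$-schemes, not necessarily of finite type over $S$, the six operations preserve valuative $E$-compatibility. For each $q$, the operations $\otimes$, $f^*$, $Rf_*$, $Rf_!$, $Rf^!$ preserve $(E,q)$-compatibility.
\end{theo}

\begin{theo}\label{th.comp}
Let $A$ be as in \ref{th.main}. A system on a scheme of finite type over $A$ is $E$-compatible if and only if it is valuatively $E$-compatible over $\Spec A$.
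\end{theo}

Now let $K$ be a nontrivially valued henselian field with finite residue field, in which the $\ell_\lambda$ are invertible. For $\sigma\in W_K$, call a system $L$ on a $K$-scheme $X$ of finite type \emph{$\sigma$-compatible} if $\Tr(\sigma,L_{\bar x})\in E$ for all $x\in X(\overline K{}^\sigma)$.

\begin{theo}\label{th.sigma}
Let $\sigma\in W_K$ have nonzero degree.

\textup{(a)} On $K$-schemes of finite type, $\otimes$, $f^*$, $Rf_*$, $Rf_!$, $Rf^!$ preserve $\sigma$-compatibility. If $L$ is $\sigma^{-1}$-compatible and $N$ is $\sigma$-compatible, then $\RHom(L,N)$ and the Verdier dual $\bD L$ are $\sigma$-compatible.

\textup{(b)} Suppose that $\deg\sigma>0$. Let $X$ be of finite type over $\cO_K$, and let $L$ be $\sigma$-compatible on $X_K$. Then $\Tr(\sigma,(R\Psi L)_{\bar y})\in E$ for every closed point $\bar y$ of the geometric special fibre fixed by $\sigma$.
\end{theo}

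\begin{remk}\label{rk}
(i) Theorem \ref{th.sigma} fails for $K=\F_q$ and $\sigma=F$. Let $j$ be the inclusion of $\mathbb A^1-\mathbb A^1(\F_q)$ in $\mathbb A^1$. The system $(\Qlb,0)$ on the source is vacuously $F$-compatible, but its direct image has trace $(1-q,0)$ at the origin. The theorem also fails for $\sigma=1$ in positive characteristic: compare $\Qlb$ with an Artin--Schreier sheaf on $\mathbb A^1$.

(ii) Over a general base, locally closed points do not suffice. Let $\ell$ be odd. For $s\in\Z_\ell$, let $\chi_s$ be the $s$-th power of the pro-$\ell$ part of the cyclotomic character, a sheaf on $\Spec\Z[1/\ell]$. Its trace at a prime $r$ is $\exp(-s\log r)$. The $\ell$-adic logarithms $\log r$ are linearly independent over $\Q$. Hence a nonzero rational polynomial in these traces is a nonzero analytic function of $s$, and has finitely many zeros. Choose $s$ making the traces algebraically independent. Fix a prime $p\ne\ell$, and let $E$ be generated by the traces at the primes $r\ne p,\ell$. Then $\chi_s$ has traces in $E$ at all closed points of $\Spec\Z[1/p\ell]$, while its direct image has trace $(1-p)\exp(-s\log p)\notin E$ at $p$.

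We do not decide whether closed points suffice over $\Z$ when $E$ is a number field. That question contains the compatibility of global Galois representations at ramified primes.

(iii) One cannot replace the complexes by their cohomology in a fixed degree. Over a local field, the double cover of Tate curves $\Gm/a^{2\Z}\to\Gm/a^{\Z}$ splits over every closed point. The associated sheaf of rank one is therefore compatible with $\Qlb$, but its geometric $H^0$ vanishes.
\end{remk}

\section{Galois descent and weighted alterations}\label{s2}

\begin{ssect}\label{ss.base}
A \emph{Frobenius base} is the spectrum $T$ of a henselian local ring, with a structure of Frobenius field on the perfect closure $M_0$ of its residue field. Thus $\pi_1(T)\simeq\widehat\Z$ is generated by $F$. We write $T_m$ for the connected \'etale cover of degree $m$, and $\widetilde T$ for the strict henselization. An \emph{$F$-point} of a $T$-scheme $X$ is a morphism $x\colon\Spec M\to X$ such that $M$ is a perfect field and $\Gal(\overline M/M)\to\pi_1(T)$ is bijective. The notation $t_L(x)$ makes sense for $F$-points.

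By an \emph{alteration} we mean a projective, dominant, generically finite morphism of integral schemes.
\end{ssect}

\begin{defn}\label{def.wa}
A \emph{weighted alteration} of an integral $T$-scheme $X$ is a finite family of alterations $\pi_i\colon Y_i\to X$, with weights $w_i\in\Q$, such that
\[\sum_i w_i\,\#\{\text{lifts of $x$ to $Y_i$}\}=1\]
for every $F$-point $x$ lying over the generic point of $X$. If there is no such $x$, the empty family qualifies.
\end{defn}

\begin{ssect}\label{ss.twist}
The condition involves only the function fields. Weighted alterations can be composed, the weights being multiplied. They can be pulled back along a dominant morphism $X'\to X$ of integral schemes, by taking the reduced components of $Y_i\times_XX'$ that dominate $X'$.

Let a finite group $G$ act on a $T$-scheme $Y$ that has an ample line bundle. For $g\in G$ and $g^m=1$, Galois descent along $T_m\to T$ gives a form $Y_g$ of $Y$. It satisfies $Y_g\times_TT_m\simeq Y\times_TT_m$, and
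\[Y_g(M)=\{z\in Y(\overline M): Fz=gz\}\]
for every $F$-point $\Spec M\to T$. Suppose that $Y\to X$ is $G$-invariant, and that its geometric generic fibre is a single $G$-orbit. For each $z$ in this orbit, the number of $g$ with $Fz=gz$ is the order of the stabilizer. So a generic $F$-point of $X$ has exactly $\#G$ lifts to $\coprod_gY_g$. If $Y\to X$ is projective, the dominant components of the $Y_g$, with weights $1/\#G$, therefore form a weighted alteration.
\end{ssect}

\begin{lemm}\label{lem.wa}
Let $(\pi_i\colon Y_i\to X,w_i)$ be a weighted alteration, with $X$ excellent. Every sufficiently small dense open $U\subset X$ has the following property. Let $\tau$ be a homomorphism from the Grothendieck group $K(U,\Qlb)$ to $\Qlb$, such that $\tau(N\otimes\chi)=\chi(F)\tau(N)$ for all characters $\chi$ of $\pi_1(T)$ of finite order. Then
\[\tau(L)=\sum_iw_i\,\tau(\pi_{i*}\pi_i^*L)\qquad\text{for all }L\in D^b_c(U,\Qlb).\]
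\end{lemm}

\begin{proof}
Take $U$ normal, and such that each $\pi_i$ is, over $U$, a finite universal homeomorphism followed by a finite \'etale cover. Let $\Sigma_i$ be the corresponding $\pi_1(U)$-set, so that $\pi_{i*}\pi_i^*L=L\otimes\Qlb[\Sigma_i]$. Consider the locally constant class function
\[\theta(\gamma)=1-\sum_iw_i\,\#\Sigma_i^\gamma\]
on $\pi_1(U)$. Suppose that $\gamma$ maps to $F$, and lift it to an automorphism of an algebraic closure of the function field. The fixed field of the lift is a generic $F$-point, so $\theta(\gamma)=0$.

By compactness, there is an $m$ such that $\theta$ vanishes on the preimage of $F\in\Gal(T_m/T)$. Let $\chi$ be a faithful character of this cyclic group. Then $\theta=(\chi-\chi(F))\theta'$ for a locally constant class function $\theta'$. Write $\theta'=\sum_b c_b\Tr N_b$, where the $N_b$ are representations with finite image. In $K(U,\Qlb)\otimes\Qlb$ we obtain
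\[[L]-\sum_iw_i[\pi_{i*}\pi_i^*L]=\sum_bc_b\bigl([L\otimes N_b\otimes\chi]-\chi(F)[L\otimes N_b]\bigr),\]
and $\tau$ kills the right side.
\end{proof}

\begin{ssect}\label{ss.dJ}
Let $U_0\to Y_0$ be an open immersion, or the inclusion of the generic point. A \emph{nodal tower} over $(Y_0,U_0)$ consists of flat projective nodal curves $Y_d\to\dots\to Y_0$ with geometrically connected fibres, and of divisors $H_i\subset Y_i$ that lie in the smooth locus and are finite \'etale over $Y_{i-1}$. We define $U_i$ as the preimage of $U_{i-1}$ in $Y_i-H_i$, and we require $Y_i$ to be smooth over $U_{i-1}$. If $Y_0$ is integral and $U_0\neq\emptyset$, then $Y_d$ is integral.

We use de Jong's theorem in the following form (\cite[5.9]{dJ97}, \cite[4.4.3]{Vid}). Let $X\to P$ be a projective dominant morphism of integral excellent schemes, with $P$ affine and with geometrically irreducible generic fibre. Let $U\subset X$ be a dense open. Then there are a finite group $G$, a $G$-equivariant nodal tower $Y_d\to Y_0$ with $U_0$ dense open, and compatible $G$-invariant alterations $Y_d\to X$ and $Y_0\to P$. Moreover $U_d$ maps into $U$, and $G$ is transitive on the geometric generic fibres of both alterations.
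\end{ssect}

\begin{prop}\label{prop.val}
Let $M$ be a Frobenius field and $T=\Spec\cO_M$. Let $X$ be integral, projective and flat over $T$, and let $U\subset X_M$ be a dense open. Then $X$ has a weighted alteration by nodal towers over $(T,\Spec M)$ whose opens $U_d$ map into $U$.
\end{prop}

\begin{proof}
If $\Spec M'\to X_M$ is an $F$-point, then $M$ is algebraically closed in $M'$. So we may assume that $X_M$ is geometrically irreducible. Embed $X$ in $\mathbb P^n_T$. Choose a finitely generated subring $R\subset\cO_M$ such that $X_M$ and $U$ are defined over $\Frac R$, and apply \ref{ss.dJ} to the closure in $\mathbb P^n_R$.

Pull back to $T$ and twist. This gives nodal towers $Y_{d,g}\to Y_{0,g}$. The generic fibre of $Y_{0,g}$ is finite over $M$, so $Y_{0,g}(M')=Y_{0,g}(M)=Y_{0,g}(\cO_M)$ for $M'$ as above. The fibres of $Y_{d,g}$ over these finitely many sections are nodal towers over $(T,\Spec M)$. Being flat over $T$, they map to $X$. By the count in \ref{ss.twist}, they form a weighted alteration with weights $1/\#G$.
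\end{proof}

\section{Regular weighted alterations over complete local rings}\label{s3}

\begin{theo}\label{th.alt}
Let $T=\Spec A$ be a Frobenius base with $A$ complete and noetherian. Let $X$ be integral and projective over $T$, and let $U\subset X$ be a dense open. There is a weighted alteration $(Y_i,w_i)$ of $X$ such that each $Y_i$ is regular and carries a strict normal crossings divisor whose complement maps into $U$.
\end{theo}

\begin{proof}
We use induction on $d=\dim A$. We may always replace $X$ by the members of a weighted alteration.

We may also normalize $X$ and replace $A$ by $A'=H^0(X,\cO_X)$, which is a complete normal local domain, finite over $A$. Indeed, if the residue extension of $A'/A$ is not purely inseparable, then $X$ has no $F$-point. Otherwise $\Spec A'$ is a Frobenius base giving the same $F$-points. After this replacement, the generic fibre of $X\to T$ is geometrically irreducible.

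(a) \emph{Reduction to a blow-up.} Apply \ref{ss.dJ} to $X\to T$ and twist. We obtain nodal towers $Y_{e,g}\to Y_{0,g}$, and the components of the $Y_{0,g}$ are alterations of $T$. Suppose that the theorem holds for these components. Pulling back the towers, we get a weighted alteration of $X$ by nodal towers over regular schemes, with $U_0$ the complement of a strict normal crossings divisor.

For such a tower, $(Y_e,Y_e-U_e)$ is log regular, by \cite[VI~1.9]{ILO} applied to each curve. A log regular scheme has a resolution by a log blow-up \cite[5.10]{Niz}. This is projective, it is an isomorphism over $U_e$, and the boundary becomes a normal crossings divisor. Blowing up strata makes the divisor strict \cite[2.4]{dJ96}.

So we may assume that $X\to T$ is an alteration, and then that $A$ is normal and $X$ is the blow-up of an ideal $J\ne0$. If $d\le1$, then $X=T$ is regular and we are done. Let $d\ge2$, and let $\kappa$ be the residue field of $A$.

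(b) \emph{Choice of coordinates.} We reduce to the case where $A$ is finite over a subring $R=\fo[[t_1,\dots,t_n]]$ with residue field $\kappa$, and one of the following holds.
\begin{itemize}
\item $\fo$ is a field, $n=d$, and $A$ is generically \'etale over $R$. We then put $\varpi=1$.
\item $\fo$ is a complete discrete valuation ring with uniformizer $\varpi$, $n=d-1$, and $A$ is \'etale over the prime $\varpi R$.
\end{itemize}
In equal characteristic $0$, this is Cohen's theorem. In characteristic $p$, it is the Cohen--Gabber theorem \cite[IV~2.1.1]{ILO}: a reduced equidimensional complete noetherian local $\F_p$-algebra is finite and generically \'etale over a power series subring over a coefficient field.

In mixed characteristic $(0,p)$ we follow \cite[IV]{ILO}. Let $k_0=\bigcap_r\kappa^{p^r}$ and $W=W(k_0)\subset A$. Let $\mathfrak p$ be a minimal prime of $pA$. The largest perfect subfield of $\Frac(A/\mathfrak p)$ lies in the normalization of $A/\mathfrak p$, since all discrete valuations are trivial on it. It thus embeds in the largest perfect subfield of a finite extension of $\kappa$, and so is algebraic over $k_0$ (see \cite[IV~\S3]{ILO}). This is the hypothesis of Epp's theorem for $W\to A_{\mathfrak p}$ (\cite{Epp}, \cite[Tag 09F9]{Sta}). The theorem gives a finite extension $W'$ of $W$ over which the normalization of $A_{\mathfrak p}\otimes_WW'$ has all ramification indices equal to one. As $k_0$ is perfect, this persists when $W'$ is enlarged. We take $W'$ generically Galois over $W$, with group $G$, and suitable for all $\mathfrak p$.

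Put $q=q(M_0)$. We have $\F_q\subset k_0$, and $T_m\to T$ is induced by $W(\F_{q^m})/W(\F_q)$. So the twists of $T\otimes_WW'$ have the form $T\otimes_WW'_g$, where $W'_g$ is a product of complete discrete valuation rings finite over $W$. The normalizations of their components form a weighted alteration of $T$, which we pull back to $X$. Twisting does not change ramification indices. We may therefore assume that $A$ contains a complete discrete valuation ring $W_1$, with perfect residue field $k_1$ and uniformizer $\varpi$, such that $A/\varpi$ is generically reduced.

Since $A$ is a normal excellent domain, $A/\varpi$ is reduced and equidimensional. Apply the Cohen--Gabber theorem to it. Lift the resulting variables to $A$, and lift the coefficient field to a map $C\to A$ from a Cohen ring of $\kappa$. This map is $W(k_1)$-linear, because $k_1$ is perfect. Put $\fo=C\otimes_{W(k_1)}W_1$. Then $R\to A$ is finite by Nakayama's lemma, and injective for reasons of dimension. Over the prime $\varpi R$ it is flat with \'etale fibre, as required.

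(c) \emph{Algebraization.} Multiplying $J$ by an element of $(\Frac A)^\times$ does not change $X$. By the approximation theorem for Krull domains, we may thus assume that $J\subset A$ lies in no minimal prime of $\varpi A$. We can then choose a nonzero $h\in R$, prime to $\varpi$, such that $h\in J$, the algebra $A[1/h]$ is \'etale over $R$, and $X[1/\varpi h]\subset U$.

Put $t=t_n$. After a substitution $t_i\mapsto t_i+t^{N_i}$ for $i<n$, the Weierstrass preparation theorem allows us to assume that $h$ is a distinguished polynomial in $t$ over
\[B=\fo[[t_1,\dots,t_{n-1}]].\]
Multiplying by $t$, we make its degree positive. Let $R_0$ be the henselization of $B[t]$ at $(\mathfrak m_B,t)$. For all $r$ we have $R_0/h^r=B[t]/h^r=R/h^r$. So $R$ is the $h$-adic completion of $R_0$, as well as its maximal-adic completion. In particular $R_0\to R$ is regular.

By Elkik's theorem \cite[Th.~5]{Elk}, $R_0[1/h]$ and $R[1/h]$ have equivalent categories of finite \'etale algebras. Let $A_0$ be the normalization of $R_0$ in the algebra corresponding to $A[1/h]$. The ring $A_0\otimes_{R_0}R$ is normal, hence equal to $A$. Since $h\in J$ and $A_0/h=A/h$, the ideal $J$ comes from $A_0$.

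Now write $R_0$ as a filtered colimit of \'etale $B[t]$-algebras. We find a $B[t]$-algebra $A_1$ of finite type, an ideal $J_1\subset A_1$, and a regular homomorphism $A_1\to A$ with $J=J_1A$. After localizing, $A_1$ is a domain. Let $X_1$ be an integral projective compactification over $B$ of the blow-up of $J_1$. Let $U_1$ be the open subset of this blow-up where $\varpi h$ is invertible. Then $X\to X_1$ is regular, and the preimage of $U_1$ lies in $U$.

The ring $B$ has dimension $d-1$ and residue field $\kappa$. So $\Spec B$ is a Frobenius base with the same fundamental group as $T$, and the induction hypothesis applies to $(X_1,U_1)$. Pull the resulting weighted alteration back to $X$. A regular base change preserves regularity and strict normal crossings, so this proves the theorem.
\end{proof}

\section{Local traces of direct images and nearby cycles}\label{s4}

In this section $I$ is finite, $T$ is a Frobenius base, and the $\ell_\lambda$ are prime to $q=q(M_0)$. For a $T$-scheme $Y$, we write $Y(M_0)$ for the set of $T$-morphisms $\Spec M_0\to Y$.

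\begin{ssect}\label{ss.model}
We treat two cases together. A \emph{model} is a diagram $U\xrightarrow{j}Y^\circ\xrightarrow{\nu}Y$ of one of the following kinds.
\begin{itemize}
\item[(N)] $T$ is noetherian and excellent. The scheme $Y$ is regular and of finite type over $T$, and $U$ is the complement of a strict normal crossings divisor $D$. The open $Y^\circ$ is the complement of a union $D'$ of components of $D$.
\item[(V)] $T=\Spec\cO_M$, with $M$ a nontrivially valued Frobenius field, so that $M_0=\F_q$. The scheme $Y=Y_d$ is a nodal tower over $(T,\Spec M)$, with $U=U_d$ and $Y^\circ=Y_M$.
\end{itemize}
In case (V), we reserve the word \emph{generization} for those given by sections over $\cO_M$. In that case the restriction of $R\nu_*$ to the special fibre is the nearby cycle functor, because $\widetilde T$ has generic point $\Spec\overline M$. For any scheme of finite type over $\cO_M$, this functor preserves constructibility (\cite[4.2.5]{Hub}, \cite[4.1]{HS}).

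A lisse $\Qlb$-sheaf on $U$ is \emph{small} if it has a lattice whose reduction modulo $\ell^2$ is constant on $U\times_T\widetilde T$. A system is small if all its cohomology sheaves are lisse and small.
\end{ssect}

The following is a form of the classical computation of vanishing cycles for nodal curves \cite[XV]{SGA7}.

\begin{lemm}\label{lem.node}
Let $B$ be a strictly henselian local ring in which $\ell$ is invertible, and put $\Lambda=\Z/\ell^n$. Let $C$ be the henselization of a nodal curve over $B$ at a rational point $c$ of the special fibre. Let $g\colon Z\to\Spec B$ be quasi-compact and quasi-separated, and let $N$ be a sheaf of $\Lambda$-modules on $Z$. Put $\Gamma=R\Gamma(Z,N)$.

\textup{(a)} Suppose that $c$ is a smooth point. Then $R\Gamma(C_Z,N)=\Gamma$. Let $u=0$ define a section through $c$, with complement $j\colon C'\to C$. Then $R\Gamma(C_Z,j_!N)=0$ and $R\Gamma(C'_Z,N)=\Gamma\oplus\Gamma(-1)[-1]$.

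\textup{(b)} Suppose that $C$ is the henselization of $uv=a$ at the origin, and that $N$ vanishes where $a=0$. Then $R\Gamma(C_Z,N)=\Gamma\oplus\Gamma(-1)[-1]$.

In both cases the second summand is given by cup product with the Kummer class of $u$.
\end{lemm}

\begin{proof}
Part (a) follows from smooth base change and relative purity \cite[XVI]{SGA4}.

For (b), let $Q$ be the affine conic $uv=a$ over $B$, and let $\mathcal K$ be the derived direct image of $N$ under $Q_Z\to Q$. On the smooth locus, $\mathcal K$ is the pullback of $Rg_*N$. The projective closure of $Q$ is smooth along its boundary, which consists of two disjoint sections. So relative purity and proper base change give $R\Gamma(Q,\mathcal K)=R\Gamma(Q_s,\mathcal K)$, where $Q_s$ is the special fibre.

On $Q_s$, the natural map from the constant complex $\Gamma$ to $\mathcal K$ is an isomorphism away from the origin. Moreover $Q_s$, a union of two crossing lines, is acyclic. Hence
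\[R\Gamma(Q_Z,N)\simeq\mathcal K_c=R\Gamma(C_Z,N).\]
The same compactification shows that the direct image of $N$ under $Q_Z\to Z$ commutes with base change. Where $a\neq0$, the function $u$ identifies the fibres with $\Gm$. So this direct image is $N\oplus N(-1)[-1]$.
\end{proof}

\begin{prop}\label{prop.model}
Consider a model and a point $y\in Y(M_0)$. Let $Y_{(y)}$ be the henselization at $y$, and let $L$ be a small system on $U$.

\textup{(a)} The point $y$ has a generization $x_y$ in $U$.

\textup{(b)} We have $t_L(x)=t_L(x_y)$ for every $F$-point $x$ of $U\times_YY_{(y)}$.

\textup{(c)} We have $t_{R\nu_*j_!L}(y)=c(y)\,t_L(x_y)$, where $c(y)$ is an integer depending only on the model and on $y$. In case \textup{(N)} with $Y^\circ=U$, it is a power of $1-q$.
\end{prop}

\begin{proof}
(a) In case (N), take $x_y=y$ if $\cO_{Y,y}$ is a field. Otherwise choose regular parameters $t_1,\dots,t_e$ that include equations of the branches of $D$. The equations $t_1=\dots=t_e$ define a trait whose generic point lies in $U$. Apply \ref{ss.frob}(c) to it.

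In case (V), let $y_i$ be the image of $y$ in $Y_i$. Given a section of $Y_{i-1}$ through $y_{i-1}$ that is generically in $U_{i-1}$, we lift it to $Y_i$. If $y_i$ is a smooth point of its fibre, an \'etale coordinate identifies the lifts through $y_i$ with the maximal ideal of $\cO_M$. At most one of them is generically in $H_i$.

If $y_i$ is a node, the henselized curve has the equation $Q(u,v)=a$, with $Q$ a nondegenerate binary quadratic form \cite[XV~1.3.2]{SGA7}. Here $a$ lies in the maximal ideal, and $a\ne0$ because the generic fibre is smooth. The value group is divisible, so $a=b^2a'$ with $a'$ a unit. The equation $Q=a'$ has a solution over $\F_q$, hence over $\cO_M$ by Hensel's lemma. Multiplying this solution by $b$ gives the required lift.

(b) Fix $\ell=\ell_\lambda$. Put $\Omega_0=U\times_YY_{(y)}$ and $\Omega=\Omega_0\times_T\widetilde T$. Thus $\Omega$ is the preimage of $U$ in the strict henselization of $Y$ at $y$. We claim that there is a morphism
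\[(u_1,\dots,u_r)\colon\Omega\to\mathbb G^r_{m,\widetilde T}\]
inducing isomorphisms on cohomology with coefficients $\Z/\ell^n$, and that the eigenvalues of $F$ on $H^1(\Omega,\Q_\ell)$ are $\pm q$.

In case (N), take equations of the branches of $D$ and use absolute purity \cite[XVI~3.1]{ILO}. In case (V), apply \ref{lem.node} at each stage of the tower, with $N$ constant on the preimage $Z$ of $U_{i-1}$ in the strict henselization of $Y_{i-1}$. One unit $u$ is added whenever $y_i$ lies on $H_i$ or is a node. In the first situation, $F$ fixes its Kummer class $[u]$. At a node, $a$ is invertible on $Z$, and $Q$ splits over the strict henselization as a product $uv$ of linear forms. Up to units, $F$ fixes or exchanges these forms. Since $[u]+[v]=[a]$, it acts on $[u]$ by a sign $\varepsilon_i$, modulo classes from $Z$. This proves the claim.

The isomorphism on cohomology extends to all successive extensions of the constant sheaf $\F_\ell$, hence to the Kummer covers of $\ell$-power degree. In the limit, the cover of $\Omega$ obtained by extracting all $\ell$-power roots of the $u_i$ is connected and has $H^1(-,\F_\ell)=0$. Therefore the maximal pro-$\ell$ quotient of $\pi_1(\Omega)$ is $\Pi=\Z_\ell(1)^r$.

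On a small sheaf, $\pi_1(\Omega)$ acts through $\Pi$. The finitely many characters of $\Pi$ that occur are permuted by $F$. So they are trivial on $(F^m-1)\Pi$ for some $m\geq1$, and this subgroup has finite index by the claim. Their values are thus roots of unity congruent to $1$ modulo $\ell^2$, hence equal to $1$. So the normal subgroup $\pi_1(\Omega)$ of $\pi_1(\Omega_0)$ acts unipotently. Consequently, on $\Omega_0$ a small sheaf is a successive extension of sheaves pulled back from lisse sheaves on $T$. Such a sheaf has the same trace at all $F$-points. As $x_y$ factors through $\Omega_0$, this gives (b).

(c) By the filtration just obtained, it suffices to show that $t_{R\nu_*j_!\Q_\ell}(y)$ is an integer independent of $\ell$.

In case (N), the class of $j_!\Q_\ell$ is the alternating sum of the constant sheaves on the intersections of the components of $D$ not in $D'$, the empty intersection being $Y^\circ$. By absolute purity, each intersection whose closure contains $y$ contributes $\pm(1-q)^{r'}$, where $r'$ is the number of branches of $D'$ at $y$. The others contribute $0$.

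In case (V), apply \ref{lem.node} at each stage again. Now $Z$ is the generic fibre of the strict henselization of $Y_{i-1}$, and $N$ is the extension by zero of the constant sheaf from the preimage of $U_{i-1}$. The trace is $0$ if some $y_i$ lies on $H_i$. Otherwise it is $\prod(1-\varepsilon_iq)$, the product being taken over the nodes.
\end{proof}

In \ref{lem.model} and \ref{prop.loc}, $X$ is projective over $T$. In case (N), $T$ is complete and $\nu\colon X^\circ\to X$ is an open immersion. In case (V), $\nu\colon X^\circ\to X$ is the inclusion of the generic fibre. Let $L$ be a system on $X^\circ$.

\begin{lemm}\label{lem.model}
Suppose that $X$ is integral and $X^\circ\neq\emptyset$. Then there are a weighted alteration $(\pi_i\colon Y_i\to X,w_i)$ and models $U_i\to\pi_i^{-1}(X^\circ)\to Y_i$ such that $L|U_i$ is small.
\end{lemm}

\begin{proof}
Choose a normal dense open of $X^\circ$ on which $L$ has lisse cohomology sheaves. Choose lattices in them, and a finite Galois \'etale cover trivializing the lattices modulo $\ell_\lambda^2$. The system $L$ is small on every twist of this cover. By \ref{ss.twist}, projective compactifications over $X$ of the components of the twists form a weighted alteration. In case (N), blow up in each of them the preimage of $X-X^\circ$, to make it a divisor. Now apply \ref{th.alt} or \ref{prop.val}.
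\end{proof}

\begin{prop}\label{prop.loc}
For $y\in X(M_0)$, the trace $t_{R\nu_*L}(y)$ is a $\Q$-linear combination of the $t_L(x)$, where $x$ runs over the generizations of $y$ in $X^\circ$.
\end{prop}

We prove this together with the following auxiliary trace formula. For related formulas in residue characteristic zero, see \cite{Nic,HL}.

\begin{lemm}\label{lem.c}
Let $M$ be a Frobenius field with $q(M)$ prime to the $\ell_\lambda$. Let $N$ be a system on a separated $M$-scheme $Z$ of finite type. Then $\Tr(F,R\Gamma_c(Z_{\overline M},N))$ is a $\Q$-linear combination of the $t_N(z)$, $z\in Z(M)$.
\end{lemm}

\begin{proof}[Proof of \ref{prop.loc} and \ref{lem.c}]
We first prove \ref{prop.loc}, assuming \ref{lem.c} for the field $M_0$. We may assume that $X^\circ$ is dense in $X$. We use induction on $\dim X$ in case (N), and on $\dim X^\circ$ in case (V).

Let $\Theta$ be the $\Q$-span of the $t_L(x)$ in the statement. The induction hypothesis applies to the restriction of $L$ to any nowhere dense closed subset. So it suffices to find a dense open $j'\colon U'\to X^\circ$ such that the trace of $R\nu_*j'_!(L|U')$ at $y$ lies in $\Theta$. In particular, we may assume that $X$ is integral.

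Take models $U_i\xrightarrow{j_i}Y_i^\circ\xrightarrow{\nu_i}Y_i$ as in \ref{lem.model}. Take $U'$ as in \ref{lem.wa}, so small that $U_i'=\pi_i^{-1}(U')$ lies in $U_i$. Let $N_i$ be the image under $R\nu_{i*}$ of the extension by zero of $L|U'_i$ to $Y_i^\circ$. The functional $N\mapsto t_{R\nu_*j'_!N}(y)$ satisfies the hypothesis of \ref{lem.wa}. With proper base change, we get
\[t_{R\nu_*j'_!(L|U')}(y)=\sum_iw_i\Tr\bigl(F,R\Gamma(Y_{i,\bar y},N_i)\bigr).\]
By \ref{lem.c} for $M_0$, this is a $\Q$-linear combination of the $t_{N_i}(z)$, with $z\in Y_i(M_0)$ over $y$.

Generizations of $z$ map to generizations of $y$. The closure of $U_i-U_i'$ has smaller dimension than $X$, in the sense of our induction. Hence
\[t_{N_i}(z)\equiv t_{R\nu_{i*}j_{i!}(L|U_i)}(z)\pmod\Theta.\]
By \ref{prop.model}, the right side equals $c(z)t_L(x_z)$, which lies in $\Theta$. This completes the induction.

For finite $M$, \ref{lem.c} follows from Grothendieck's trace formula. So \ref{prop.loc} holds in case (V). Now let $M$ be nontrivially valued. By stratification and extension by zero, we may assume in \ref{lem.c} that $Z$ is the generic fibre of a projective $\cO_M$-scheme $X$. Proper base change and Grothendieck's formula give
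\[\Tr(F,R\Gamma(Z_{\overline M},N))=\sum_{y\in X(\F_q)}t_{R\nu_*N}(y),\]
and case (V) applies to each term. This proves \ref{lem.c} for all $M$, and hence \ref{prop.loc} in case (N).
\end{proof}

\begin{theo}\label{th.span}
Let $f\colon X\to Y$ be a morphism of finite type of noetherian quasi-excellent schemes, and let $L$ be a system on $X$, with $I$ finite. Let $y\colon\Spec M_0\to Y$ be a morphism, where $M_0$ is a Frobenius field algebraic over $\kappa(y)$ and $q(M_0)$ is prime to the $\ell_\lambda$. Then there are $c_1,\dots,c_n\in\Q$ and points $x_1,\dots,x_n$ of $X$ such that the $f\circ x_a$ are generizations of $y$ and
\[t_{Rf_*L}(y)=\sum_a c_a\,t_L(x_a).\]
\end{theo}

\begin{proof}
Let $\kappa$ be the separable closure of $\kappa(y)$ in $M_0$. Let $A$ be the completion of a local ind-\'etale $\cO_{Y,y}$-algebra with residue field $\kappa$. Then $T=\Spec A$ is a Frobenius base. The map $\cO_{Y,y}\to A$ is formally smooth with quasi-excellent source, hence regular \cite{And}. By Popescu's theorem \cite{Pop} and smooth base change, $Rf_*$ commutes with regular base change. So we may assume that $Y=T$.

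By Mayer--Vietoris, we may assume that $X$ is quasi-affine. Choose an open immersion $\nu\colon X\to\overline X$ into a projective $T$-scheme. Then $(Rf_*L)_{\bar y}=R\Gamma(\overline X_{\bar y},R\nu_*L)$. Apply \ref{lem.c}, and then \ref{prop.loc}.
\end{proof}

\section{Comparison of the definitions and end of the proofs}\label{s5}

\begin{ssect}
\begin{proof}[Proof of \ref{th.qe}]
Fix $q$. Stability under $\otimes$ and $f^*$ is clear. For $Rf_!$, apply \ref{lem.c} to the fibres.

For $Rf_*$, let $y\colon\Spec M_0\to Y$ be a Frobenius point over $S$. By \ref{ss.frob}(b), we may assume that $M_0$ is algebraic over $\kappa(y)$. In the notation of \ref{ss.frob}(c), $\cO_M$ is the preimage of $\cO_{M_0}$ in $V$. So every generization of $y$ is a Frobenius point over $S$ with the same $q$, and \ref{th.span} applies.

The assertion for $Rf^!$ is local, so we may factor $f$ as a closed immersion $i$ followed by a smooth morphism. For a smooth morphism, $Rf^!$ is a twist and shift of $f^*$. For $i$, with open complement $j$, use the triangle $i_*Ri^!L\to L\to Rj_*j^*L$.

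Finally, choose a stratification $(j_a\colon X_a\to X)$ such that the $j_a^*L$ have lisse cohomology sheaves. In the Grothendieck group,
\begin{equation}\label{eq.hom}
[\RHom(L,N)]=\sum_a\bigl[Rj_{a*}\bigl((j_a^*L)^\vee\otimes Rj_a^!N\bigr)\bigr].
\end{equation}
It remains to see that $(j_a^*L)^\vee$ is valuatively compatible when $L$ is. Let $x$ be a Frobenius point. By \ref{ss.frob}(a), the series $\sum_{n\ge1}\Tr(F^n,L_{\bar x})z^n$ has coefficients in $E$. It is rational over an extension of $E$, hence over $E$. Its expansion at infinity is $-\sum_{n\le0}\Tr(F^n,L_{\bar x})z^n$. So $\Tr(F^{-1},L_{\bar x})\in E$, as required.
\end{proof}
\end{ssect}

\begin{ssect}\label{ss.lift}
The remaining proofs use the following observation. Let $T$ be the spectrum of a complete noetherian local ring with residue field $\F_q$, or let $T$ be as in case (V). Let $X$ be of finite type over $T$, respectively over $M$, and let $L$ be a system on $X$. Let $x\colon\Spec M'\to X$ be a Frobenius point over $T$ with $q(M')=q$. The map $\Spec\cO_{M'}\to T$ is local with trivial residue extension, so $x$ is an $F$-point.

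Replace $X$ by an affine dense open of the closure of the image of $x$, compactify it, and apply \ref{lem.model}. By \ref{def.wa}, $x$ lifts to one of the models $U\to Y^\circ\to Y$. The lift lies over the generic point of $Y$. By properness it extends to $\cO_{M'}$, and it reduces to some $y\in Y(\F_q)$. As $\cO_{M'}$ is henselian, the lift factors through $U\times_YY_{(y)}$. By \ref{prop.model}(b),
\begin{equation}\label{eq.lift}
t_L(x)=t_L(x_y).
\end{equation}
\end{ssect}

\begin{ssect}
\begin{proof}[Proof of \ref{th.sigma}]
Put $M=\overline K{}^\sigma$ and $q=q(M)$. The operations commute with the algebraic extension $M/K$. So we may assume that $K=M$ and $\sigma=F^{\pm1}$. Part (b) is local on $X$, and follows from case (V) of \ref{prop.loc} after compactification.

In case (V), the point $x_y$ of \eqref{eq.lift} is $M$-rational. So $F$-compatibility is equivalent to $(E,q)$-compatibility over $\Spec\cO_M$. By \ref{th.qe} and \eqref{eq.hom}, this proves (a) for $\sigma=F$. In particular, $\bD$ takes $F^{-1}$-compatible systems to $F$-compatible ones.

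For $x\in X(M)$, the stalk $(\bD L)_{\bar x}$ is dual to $(Rx^!L)_{\bar x}$. So $\bD$ also takes $F$-compatible systems to $F^{-1}$-compatible ones. The case $\sigma=F^{-1}$ now follows by duality and \eqref{eq.hom}, with Mayer--Vietoris for nonseparated $f$.
\end{proof}
\end{ssect}

\begin{lemm}\label{lem.blow}
Let $O$ be a noetherian local ring. Let $\mathfrak p$ be a prime such that $O/\mathfrak p$ is a discrete valuation ring and $O_{\mathfrak p}$ is regular, and let $\varphi\in O-\mathfrak p$. Blow up $N$ times in succession the closed point of the strict transform of $V(\mathfrak p)$. For large $N$, the local ring $O'$ at this closed point is regular, the last exceptional divisor is regular there, and $\varphi$ is invertible on its complement in $\Spec O'$.
\end{lemm}

\begin{proof}
Let $u\in O$ lift a uniformizer of $O/\mathfrak p$. Then $O'$ is a localization of $O[\mathfrak p/u^N]\subset O[1/u]$. The ideal $\mathfrak p'=(\mathfrak p/u^N)$ satisfies $O'/\mathfrak p'=O/\mathfrak p$ and has height $e=\dim O_{\mathfrak p}$.

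The $O/\mathfrak p$-module $\mathfrak p/\mathfrak p^2$ has rank $e$. So $\mathfrak p$ is generated by elements $s_1,\dots,s_e$ and finitely many elements $\tau$ with $u^c\tau\in\mathfrak p^2$, for a fixed $c$. For $N\geq c$ we have $\tau/u^N\in\mathfrak p'^2$. By Nakayama's lemma, the $s_i/u^N$ generate $\mathfrak p'$. Together with $u$, they therefore form a regular system of parameters of $O'$.

Finally, $\varphi$ is congruent modulo $\mathfrak p$ to a unit times some $u^{b}$. For $N>b$, it is a unit times $u^b$ in $O'$.
\end{proof}

\begin{ssect}
\begin{proof}[Proof of \ref{th.comp}]
A valuatively compatible system is $E$-compatible, by \ref{ss.frob}(a) and the remark after \ref{def.pt}.

Conversely, let $L$ be $E$-compatible, and let $x\colon\Spec M\to X$ be a Frobenius point over $A$, with $q=q(M)$. The map $A\to\cO_M$ is local. Replacing $A$ by a finite \'etale local extension, we may assume that its residue field is $\F_q$.

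(a) \emph{Suppose that $x$ lies in the special fibre.} Apply \ref{ss.lift} over $T=\Spec\F_q$, and let $j\colon U\to Y$ be the inclusion. By \eqref{eq.lift} and \ref{prop.model}(c), for some $r\geq0$,
\[(1-q)^r\,t_L(x)=t_{Rj_*(L|U)}(y).\]
The right side lies in $E$ by Gabber's theorem \cite[Th.~2]{Fuj}. So $t_L(x)\in E$. This case is due to Lu and Zheng \cite{LZ}.

From now on we may assume that $X$ has empty special fibre. Consider a model (N) whose open $U$ maps to $X$, and a point $y\in Y(\F_q)$. The point $x_y$ of \ref{prop.model}(a) lies over the generic point of a curve through $y$, and this curve is not contained in the special fibre. By the dimension formula, its function field is finite over some $\Frac(A/\mathfrak p)$ with $\dim A/\mathfrak p=1$. So $x_y$ maps to a locally closed point of $X$, where $F$ induces a Weil element. In particular, if $A$ is complete, \eqref{eq.lift} finishes the proof.

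(b) \emph{Passage to the completion.} By Artin approximation \cite{Pop}, every finite system of polynomial equations over $A$ with a solution in $\widehat A$ has one in $A$. Hence there is an $A$-algebra map from $\widehat A$ to an ultrapower of $A$, and so to an ultrapower of $\cO_M$. By \ref{ss.frob}(b), we obtain a Frobenius point of $X_{\widehat A}$ over $\widehat A$, with the same $q$ and the same trace as $x$. Applying \ref{ss.lift} over $\widehat A$, we may replace it by one whose image is a locally closed point of $X_{\widehat A}$. We denote this point by $x$ again.

(c) \emph{Return to $A$.} Replace $X$ by a regular affine dense open of the closure of the image of $x$ in $X$, on which $L$ has lisse cohomology sheaves. Take a Galois cover as in the proof of \ref{lem.model}. By \ref{ss.twist}, $x$ lifts to one of its twists, so we may assume that $L$ is small. The scheme $X_{\widehat A}$ is regular, because $A$ is excellent.

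Let $Y$ be a projective compactification of $X$ over $A$. The closure $C$ of the image of $x$ in $Y_{\widehat A}$ is an integral curve, finite over $\widehat A$. Blow up repeatedly the closed point $y$ of its strict transform. These points lie in the special fibre, so the blow-ups come from blow-ups of $Y$ and leave $X$ unchanged. Each $y$ is $\F_q$-rational, being the reduction of $x$.

After finitely many steps $C$ is regular. By \ref{lem.blow}, after finitely many more, $Y_{\widehat A}$ is regular at $y$ and the complement of $X_{\widehat A}$ is, near $y$, the regular exceptional divisor. The same then holds for $Y$ and $X$, since the completed local rings at $y$ agree. Thus a neighbourhood of $y$ in $Y$ gives a model over $\Spec A$. By \ref{prop.model}(b), $t_L(x)=t_L(x_y)$. This lies in $E$, since $x_y$ maps to a locally closed point.
\end{proof}
\end{ssect}

This completes the proof of \ref{th.main}.

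\section{Appendix: finite group actions}\label{s6}

Zheng's theorem allows pairs $(X,G)$ with $G$ a finite group, and morphisms $(f,\alpha)\colon(X,G)\to(Y,H)$. We refer to \cite[1.5]{Zhe} for the six operations in this setting. The groups act by automorphisms over the base.

Define the points of $(X,G)$ with values in a Frobenius field $M$ as those of the stack $[X/G]$. They are given by pairs $(z,g)\in X(\overline M)\times G$ with $Fz=gz$. The definitions of \S\ref{s1} extend with these points. For \ref{def.pt}, one takes the Frobenius points over $A$ with $z$ above a locally closed point. By \cite[1.15]{Zhe}, this is the notion of \cite[1.14]{Zhe} over a finite or local field.

\begin{prop}
Theorems \ref{th.main}, \ref{th.qe}, \ref{th.comp} and \ref{th.sigma}\textup{(a)} hold for equivariant systems.
\end{prop}

\begin{proof}
Let $g\in G$ satisfy $g^m=1$, and let $X'\subset X$ be a $g$-stable affine open. Let $B'\to B$ be a $\Z/m$-torsor, with $B$ affine and \'etale over $\Z$. The scheme $(X'\times B')/(\Z/m)$ is \'etale over $[X/G]$. Call it a \emph{twisted chart}.

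Every point $(z,g)$ lifts to a twisted chart. Indeed, the image of $z$ is fixed by $g$, so it has a $g$-stable affine neighbourhood. Take $B'=\Spec\Z[\mu_N,1/N]$ with $N=q(M)^m-1$, and let $B$ be its quotient by the subgroup of $(\Z/N)^\times$ generated by $q(M)$. So each notion of compatibility can be tested on twisted charts. This gives \ref{th.comp}.

Stability under pullback and $\otimes$ is clear. The functors $\RHom$, $R(f,\alpha)^!$ and $\bD$ commute with restriction to twisted charts, so the assertions about them follow from the case of schemes. The same applies to $R(f,\mathrm{id})_*$ and $R(f,\mathrm{id})_!$ when $f$ is quasi-affine, because the preimage of a twisted chart is then a scheme.

For general $f$, choose a $G$-stable dense affine open $j\colon U\to X$. Both $j$ and $fj$ are quasi-affine. The cones of $L\to Rj_*j^*L$ and $j_!j^*L\to L$ are compatible and supported on $X-U$. We conclude by noetherian induction.

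It remains to treat $(\mathrm{id},\alpha)_*\simeq(\mathrm{id},\alpha)_!$. By the character formula for invariants and induction \cite[1.9]{Zhe}, the trace of $(\mathrm{id},\alpha)_*L$ at $(z,h)$ is
\[\frac1{\#G}\sum_{s\in H}\ \sum_{\alpha(g)=s^{-1}hs}t_L(s^{-1}z,g).\]
This is a rational combination of traces of $L$ at points with values in the same field.
\end{proof}

\end{document}
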